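\documentclass[12pt]{amsart}
\usepackage{times,amsmath,amssymb,amsthm}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\C{\mathbb C}
\newcommand\T{\mathbb T}
\newcommand\n{\mathfrak n}
\newcommand\h{\mathfrak h}
\newcommand\eps{\varepsilon}
\newcommand\dist{\operatorname{dist}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Global rigidity of globally hypoelliptic actions]{Global rigidity of globally hypoelliptic abelian actions with finite loss of derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the smooth $\R^k$ actions on closed manifolds whose leafwise Laplacian is globally hypoelliptic with a finite, or only sublinear, loss of derivatives. Up to smooth conjugacy they are exactly the actions of Diophantine abelian normal subgroups on nilmanifolds. The step of the nilmanifold is at most $k$, and every step occurs. Nothing is assumed about homogeneity, dimension or topology. It follows that a real-analytic action whose leafwise Laplacian is globally hypoelliptic in both the smooth and the analytic sense is analytically conjugate to an action by translations on a nilmanifold.
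\end{abstract}

\maketitle

\section{Introduction}

\subsection{Global hypoellipticity and loss of derivatives}
Throughout, $\rho$ is a smooth locally free action of $\R^k$ on a closed connected manifold $M$ of dimension $n$. We write $\varphi_t$ for the diffeomorphism given by $t\in\R^k$ and $X_v$ for the generator in the direction $v$. The generators $X_1,\dots,X_k$ in the coordinate directions define the \emph{leafwise Laplacian}
$$L=X_1^2+\dots+X_k^2 .$$
The action is \emph{globally hypoelliptic} (GH) if a distribution is smooth whenever its image under the transpose of $L$ is smooth.

A GH action preserves a smooth probability volume $\mu$, and for each $f\in C^\infty(M)$ the equation $Lu=f-\int f\,d\mu$ has a unique smooth solution $u=Gf$ of zero average (Section \ref{green}). By continuity of $G$ there are integers $\sigma(r)\ge0$ such that, in Sobolev norms,
\begin{equation}\label{loss}
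\|Gf\|_r\le C_r\|f\|_{r+\sigma(r)},\qquad r=0,1,2,\dots
\end{equation}
We say that $\rho$ has \emph{finite loss} if $\sigma$ can be chosen bounded, that is, if $G$ is tame. It has \emph{sublinear loss} if $\sigma$ can be chosen with $\liminf_{r\to\infty}\sigma(r)/r=0$.

\subsection{Background: from tori to nilmanifolds}
Greenfield and Wallach \cite{GW} conjectured that every GH flow is smoothly conjugate to a Diophantine linear flow on a torus. This was verified in dimension three \cite{F,Ko} and for homogeneous flows \cite{FFRH}. In general a GH flow fibers over a linear flow on a torus of dimension $b_1(M)$ \cite{RH}.

Our subject is the case $k\ge2$, where tori are no longer the only models. Building on work of Cygan and Richardson \cite{CR}, Damjanovi\'c \cite{D} studied GH actions of $\R^2$ on 2-step nilmanifolds and proved their transversal local rigidity. She proposed tame estimates for $G$ as a general route to such results, and recorded a conjecture of Rodriguez Hertz that homogeneous GH actions exist only on nilmanifolds and infranilmanifolds. Damjanovi\'c, Tanis and Wang \cite{DTW} added the prediction that the step is at most $k$. They treated some actions with a quasi-unipotent generator on solvmanifolds and on quotients of $SL(n,\R)$. Sandfeldt then raised the problem without homogeneity.

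\begin{question}[\cite{S}]\label{question}
Is every GH action of $\R^k$ smoothly conjugate to an action by translations on a nilmanifold?
\end{question}

His results give a positive answer under strong conditions on $M$.

\begin{thm}[\cite{S}]\label{sandfeldt}
The answer is positive if $M$ is a nilmanifold, if $b_1(M)\ge n-1$, or if $k\ge n-1$.
\end{thm}

\subsection{Results}
We answer Question \ref{question} on all manifolds and in all ranks for actions with sublinear loss, and we determine which translation actions occur. The main result, Theorem \ref{main}, contains the following statement.

\medskip
{\it An action of $\R^k$ is GH with sublinear loss if and only if it is smoothly conjugate to the action on a nilmanifold $\Gamma\backslash N$ of an abelian normal subgroup of $N$ which is Diophantine on the associated torus. In that case the loss is finite and $N$ has step at most $k$.}
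\medskip

In the real-analytic category no estimate has to be assumed, because analytic hypoellipticity supplies one (Corollary \ref{analytic}).

The proof has two parts, and neither requires $k\ge2$. In Section \ref{growth} we show that sublinear loss forces the derivative of the action, transversally to the orbits, to grow subpolynomially. We test \eqref{loss} on wave packets, as is customary for a priori estimates, and use unique continuation for harmonic functions along the orbits.

In Section \ref{rigidity} we show that a GH action with such growth lives on a nilmanifold. The models are in general not equicontinuous, so the nilpotent group cannot be found by taking the closure of the action. We build it as a tower of central extensions. The first floor is the torus of \cite{RH}, and the higher floors use triviality of cocycles in the manner of \cite{S}. The main work is to prove that the tower exhausts $M$. For this we shrink the metric along the orbits, an idea suggested by Gromov's almost flat manifolds \cite{Gr} and by Carri\`ere's theorem that Riemannian foliations of polynomial growth have nilpotent structure algebra \cite{Ca}. Neither result is used.

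Section \ref{remarks} gives examples of every step and describes the limits of the theorem. Some GH translation actions, including some of those in \cite{D}, lose at least linearly many derivatives, and we do not classify actions of that kind. We also show that the theorem is false if the Laplacian is replaced by the coboundary operators.

\section{Preliminaries}

Fix a Riemannian metric on $M$, with distance $d$. The letters $C$ and $c$ denote positive constants which may change from line to line. We write $T^{o(1)}$ for a positive quantity whose logarithm is $o(\log T)$ as $T\to\infty$, uniformly in the points involved. In lower bounds we write it as $T^{-o(1)}$.

\subsection{The Green operator}\label{green}
A GH action preserves a smooth volume $\mu$ and is minimal \cite[Proposition 2.1, Corollary 2.1]{DTW}. Thus $L$ is symmetric. If $Lu=0$ then $\sum\|X_iu\|_0^2=0$, so $u$ is constant. The range of $L$ on $C^\infty(M)$ is closed (\cite[Proposition 2.4]{D}, \cite[Lemma 2.2]{S}), and therefore consists of all functions of zero average. This defines $G$. It is continuous, symmetric, and commutes with the action. In particular cocycles are trivial: for smooth functions $c_1,\dots,c_k$,
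\begin{equation}\label{cocycle}
X_ic_j=X_jc_i\ \text{ for all } i,j\quad\Longrightarrow\quad X_jG\Big(\sum_iX_ic_i\Big)=c_j-\int c_j\,d\mu .
\end{equation}

\begin{lem}\label{dense}
If $\rho$ is GH, then $\{\varphi_tx:|t|\le T\}$ is $CT^{-c}$-dense in $M$ for all $x\in M$ and $T\ge1$.
\end{lem}
\begin{proof}
Suppose that this set misses a ball of radius $\delta<1$. There is a bump function $f$ supported in the ball with $\int f\,d\mu\ge c\delta^n$ and $\|Gf\|_{C^0}\le C\delta^{-s}$, where $s$ depends only on $\rho$. Let $\chi$ be a smooth probability density supported in the unit ball of $\R^k$, and let $\chi_T(t)=T^{-k}\chi(t/T)$. Then
$$\int f\,d\mu=-\int\chi_T(t)(LGf)(\varphi_tx)\,dt=-\int\Delta\chi_T(t)\,Gf(\varphi_tx)\,dt\le CT^{-2}\delta^{-s}.$$
Hence $\delta^{n+s}\le CT^{-2}$.
\end{proof}

\subsection{Growth of derivatives}
Let $Q$ be the quotient of $TM$ by the tangent bundle of the orbits, with quotient norm $|\cdot|_Q$. The \emph{transversal growth} of $\rho$ is
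$$D(T)=\max\{\|d\varphi_t|_{Q_x}\|:\ x\in M,\ |t|\le T\},$$
with $D=1$ if $Q=0$. It satisfies $D(S+T)\le D(S)D(T)$. Since $d\varphi_tX_v=X_v$, splitting $t$ into steps of length at most one gives
\begin{equation}\label{first}
|d\varphi_tw|\le C|w|+CTD(T)|w|_Q,\qquad |t|\le T,\quad T\ge1 .
\end{equation}
Along a ray in $\R^k$, the $j$-th covariant derivative of $\varphi_t$ satisfies the linear variational equation, with an inhomogeneous term made of products of lower derivatives of total order $j$. Variation of constants and induction give
\begin{equation}\label{higher}
\|\varphi_t\|_{C^j}\le C_j\,(TD(T))^{Cj},\qquad |t|\le T,\quad j\ge1 .
\end{equation}

\subsection{Two inequalities}
We use the Remez inequality of \cite{BG}. If $P$ is a real polynomial of degree at most $J$ and $U\subset\R^q$ is a ball, then
\begin{equation}\label{remez}
\operatorname{vol}\{y\in U:\ |P(y)|<\eta^J\sup\nolimits_U|P|\}\le4q\eta\operatorname{vol}U .
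\end{equation}
We also use propagation of smallness from measurable sets (see \cite{LM}). Let $\Omega\subset\R^k$ be a bounded domain, $\Omega'\subset\Omega$ a compact set and $c>0$. There are $C>0$ and $\kappa\in(0,1)$ such that, for every harmonic function $\Phi$ on $\Omega$ and every $E\subset\Omega'$ of volume at least $c$,
\begin{equation}\label{small}
\sup\nolimits_{\Omega'}|\Phi|\le C\big(\sup\nolimits_E|\Phi|\big)^{\kappa}\big(\sup\nolimits_\Omega|\Phi|\big)^{1-\kappa}.
\end{equation}

\section{Transversal growth of actions with sublinear loss}\label{growth}

\begin{thm}\label{subpoly}
If $\rho$ is GH with sublinear loss, then $D(T)=T^{o(1)}$.
\end{thm}

Suppose instead that $D(T)\ge T^{c}$ along a sequence $T\to\infty$. Then $q=n-k\ge1$. In this section $T$ is a large term of the sequence and $R=D(T)$. A quantity is \emph{negligible} if it is $O(R^{-j})$ for every $j$. We put
$$T_i=(k+5)^{k+1-i}\,T\quad(0\le i\le k+1),\qquad \eps=R^{-K},$$
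where $K$ is a large constant chosen below. Exponents denoted by $C$ do not depend on $K$, or on the parameters $b$ and $J$ introduced later. We have $T\le R^C$, and \eqref{higher} gives $\|\varphi_t\|_{C^j}=O_j(R^{Cj})$ for $|t|\le 3T_0$.

We will apply $G$ to a wave packet and restrict the result to the orbits. This produces a potential on $\R^k$ whose sources are the return times. The estimate \eqref{loss} makes the potential negligible far from the sources, whereas its flux is not negligible.

\subsection{Choice of a covector}
For $\xi\in Q_x^*$ let $\xi(t)=\xi\circ(d\varphi_t)^{-1}\in Q^*_{\varphi_tx}$. Let $B_T$ be the ball $\{|t|\le T\}$.

\begin{lem}\label{covector}
There are $x\in M$ and a unit covector $\xi\in Q_x^*$ such that
$$E=\{t\in B_T:\ |\xi(t)|\ge R^{c_0}\ \text{ or }\ |\xi(t)|\le R^{-c_0}\}$$
has volume at least $\frac9{10}\operatorname{vol}B_T$. Here $c_0=2^{-k}/20$.
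\end{lem}
\begin{proof}
Start with a unit covector for which $h(t)=\log|\xi(t)|$ attains the value $\log R$ in $B_T$. Divide $[0,\log R]$ into $10\cdot2^k$ equal intervals. The interior of one of them has a preimage in $B_{2T}$ of volume at most $\frac1{10}\operatorname{vol}B_T$. Choose $t_0\in B_T$ such that $h(t_0)$ is its midpoint, and replace $\xi$ by $\xi(t_0)/|\xi(t_0)|$.
\end{proof}

\subsection{Close returns}
Identify a transversal disc through $x$ with the unit ball $\Sigma\subset\R^q$, so that $x=0$. We do this with bounds independent of $x$, and so that $(t,y)\mapsto\varphi_ty$ is an embedding of $B_a\times\Sigma$ for a fixed $a\in(0,1)$. Let $dy$ be the smooth measure on $\Sigma$ for which $\mu=dt\,dy$, and let $U=\{|y|<\eps\}$.

For large $K$, each $t\in B_{2T_0}$ with $\varphi_t(0)\in\frac12\Sigma$ determines a \emph{return map} $\gamma:U\to\Sigma$ and a \emph{return time} $\tau_\gamma:U\to\R^k$ by
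$$\varphi_{\tau_\gamma(y)}(y)=\gamma(y),\qquad \tau_\gamma(0)=t .$$
Their derivatives of order $j\ge1$ are $O_j(R^{Cj})$. There are at most $CT^k$ such times $t$. Every relation $\varphi_ty=y'$ with $y,y'\in U$ and $|t|\le T_0$ comes from one of these maps.

A GH action can have periods, or extremely good almost periods, so returns cannot be avoided. The next lemma finds a scale at which they all behave like periods.

\begin{lem}\label{returns}
Let $b\ge4$ be an integer and let $K$ be large enough. For large $T$ there are $T'\in\{T_1,\dots,T_{k+1}\}$, a closed ball $U'\subset U$ with center $y_0$ and radius $\delta$, and return maps $\gamma_1,\dots,\gamma_p$, $0\le p\le k$, with the following properties. Put $\lambda=(\eps\delta)^{-1}$ and $\tau_j=\tau_{\gamma_j}$, and let $V$ be the span of the $\tau_j(y_0)$.

(i) $\lambda$ is bounded by a power of $R$ which does not depend on $T$.

(ii) Each $\tau_j(y_0)$ has length at most $T'$ and lies at distance at least $T^{-k-1}$ from the span of the preceding ones. Moreover $|\gamma_jy-y|\le\lambda^{-b/2}$ on $U'$.

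(iii) If $\varphi_ty=y'$ with $y,y'\in U'$ and $|t|\le(k+4)T'$, then $|y'-y|\le\lambda^{-b/2}$ and $\dist(t,V)\le1$.
\end{lem}
\begin{proof}
Let $\eta=T^{-k-1}$, $J=10b^{k+1}+1$ and $\delta_i=\eps^{10b^i}$ for $0\le i\le k+1$. Apply \eqref{remez} to the components of the Taylor polynomials of degree $J$ of all the maps $\gamma-\mathrm{id}$. The exceptional sets have total relative volume $O(1/T)$, so some $y_0$ with $|y_0|<\eps/2$ avoids them all. Put $e(\gamma)=|\gamma y_0-y_0|+\eps^J$. Taylor's formula and Markov's inequality for polynomials give
\begin{equation}\label{nearid}
\|\gamma-\mathrm{id}\|_{C^1(U)}\le R^{CJ}\eps^{-1}e(\gamma)\le\eps^{-2}e(\gamma),
\end{equation}
provided $K>CJ$.

Let $\mathcal R_i$ be the set of return maps with $e(\gamma)\le\delta_i$ and $|\tau_\gamma(y_0)|\le T_i$. Let $p_i$ be the greatest length of a sequence in $\mathcal R_i$ in which each time $\tau_\gamma(y_0)$ is at distance at least $\eta$ from the span of the preceding ones. Since $k\ge p_0\ge\dots\ge p_{k+1}\ge0$, we have $p_i=p_{i+1}=:p$ for some $i\le k$. Take such a sequence $\gamma_1,\dots,\gamma_p$ in $\mathcal R_{i+1}$. We claim that
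\begin{equation}\label{gap}
e(\gamma)\le\eps^{-3}\delta_{i+1}\quad\text{for all }\gamma\in\mathcal R_i .
\end{equation}

By maximality, $\dist(\tau_\gamma(y_0),V)<\eta$. Dirichlet's theorem then gives integers $1\le l\le CT^k$ and $|l_j|\le R^C$ with
$$\Big|l\tau_\gamma(y_0)-\sum_jl_j\tau_j(y_0)\Big|\le a/2 .$$
Consider the points $\gamma^ly_0$ and $\gamma_1^{l_1}\cdots\gamma_p^{l_p}y_0$. By \eqref{nearid} all the maps involved are $\eps^8$-close to the identity in $C^1$. Hence both points are defined, and all intermediate points lie within $\eps^7$ of $y_0$. The two points are therefore obtained from $y_0$ by flowing for times which differ by at most $a/2+R^C\eps^7<a$. Both lie in $\Sigma$, so they coincide. Successive increments $\gamma^{j+1}y_0-\gamma^jy_0$ agree up to a relative error $\eps^8$. Thus
$$\tfrac12|\gamma y_0-y_0|\le|\gamma^ly_0-y_0|=|\gamma_1^{l_1}\cdots\gamma_p^{l_p}y_0-y_0|\le R^C\eps^{-2}\delta_{i+1},$$
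which proves \eqref{gap}.

Set $T'=T_{i+1}$ and $\delta=\eps\delta_i$. A return as in (iii) comes from a map with $e(\gamma)\le R^C\delta+\eps^J\le\delta_i$, so $\gamma\in\mathcal R_i$. Since $\lambda\le\delta_i^{-6/5}$, every $\gamma\in\mathcal R_i$ satisfies on $U$
$$|\gamma y-y|\le\eps^{-5}\delta_{i+1}\le\delta_i^{\,b-1/2}\le\lambda^{-b/2}.$$
Also $\dist(\tau_\gamma(y),V)\le\eta+R^C\delta\le1$ on $U'$. All the assertions follow.
\end{proof}

By continuity of $G$ there is an integer $s_0\ge0$ with $\|Gf\|_{C^2}\le C\|f\|_{s_0}$. From now on we use Lemma \ref{returns} with $b=2(s_0+n+2)$.

\subsection{Wave packets}
An \emph{amplitude} is a real function $A$ supported in $U'$ whose derivatives of order $j\ge0$ are $O_j(\delta^{-j})$. The estimates below are uniform over amplitudes with the same implied constants. Fix an even smooth probability density $\chi_0$ supported in $B_{a/4}$, and regard $\xi$ as a linear form on $\R^q$. Define $w_A\in C^\infty(M)$, supported in the flow box, by
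$$w_A(\varphi_sy)=\chi_0(s)A(y)e^{i\lambda\xi\cdot y}.$$

\begin{lem}\label{packet}
For $|t|\le T$ and every $r\in\Z$ we have $\|w_A\circ\varphi_{-t}\|_r\le C_r(\lambda|\xi(t)|)^r$.
\end{lem}
\begin{proof}
The function has the form $he^{i\lambda S}$, where the $j$-th derivatives of $h$ are $O_j((R^C/\delta)^j)$ and those of $S$ are $O_j(R^{Cj})$. At $\varphi_{t+s}y$ the norm of $dS$ differs from $|\xi(t+s)|$ by at most $R^C\eps$. Since $|\xi(t)|\ge R^{-1}$, the norm $|dS|$ is comparable to $|\xi(t)|$ on the support of $h$. Put $\nu=\lambda|\xi(t)|$, so that $\nu\ge R^{K-1}/\delta$. For $r\ge0$ the estimate follows by differentiation.

For $r<0$, pair with a test function $f$ and integrate by parts with the vector field $\nabla S/(i\lambda|\nabla S|^2)$, which fixes $e^{i\lambda S}$. Each step either differentiates $f$ and gains $\nu^{-1}$, or gains $R^C/(\delta\nu)\le R^{-1}$. Continue with each term until it contains $|r|$ derivatives of $f$ or has gained $\nu^{r}$. By Lemma \ref{returns}(i) the number of steps is bounded independently of $T$. The pairing is thus at most $C_r\nu^r\|f\|_{|r|}$.
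\end{proof}

Fix an amplitude $\theta\ge0$ which equals $1$ for $|y-y_0|\le\delta/2$. Put
$$w=\int\chi_0(s)\,w_\theta\circ\varphi_s\,ds,\qquad u=Gw .$$
Then $w(\varphi_sy)=\chi_1(s)\theta(y)e^{i\lambda\xi\cdot y}$ with $\chi_1=\chi_0*\chi_0$. By Lemma \ref{packet}, $\|u\|_{C^2}\le C\lambda^{s_0}$ and $\int w\,d\mu$ is negligible. For an amplitude $A$ let
$$\Phi_A(t)=\int u(\varphi_ty)A(y)e^{-i\lambda\xi\cdot y}\,dy=\langle Gw_\theta,\,w_A\circ\varphi_{-t}\rangle .$$

\begin{lem}\label{far}
$\Phi_A$ is negligible on $\{|t|\le(k+2)T',\ \dist(t,V)\ge T'/3\}$.
\end{lem}
\begin{proof}
We may assume $V\ne\R^k$. If $t\in B_T$ and $|\xi(t)|\ge R^{c_0}$, then \eqref{loss} and Lemma \ref{packet} give
$$|\Phi_A(t)|\le\|Gw_\theta\|_r\,\|w_A\circ\varphi_{-t}\|_{-r}\le C_r\lambda^{\sigma(r)}R^{-c_0r}.$$
If $|\xi(t)|\le R^{-c_0}$, symmetry of $G$ gives the same bound:
$$|\Phi_A(t)|\le\|w_\theta\|_{-r}\,\|G(w_A\circ\varphi_{-t})\|_r\le C_r\lambda^{\sigma(r)}R^{-c_0r}.$$
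The loss is sublinear and $\lambda$ is at most a fixed power of $R$. So $\Phi_A$ is negligible on the set $E$ of Lemma \ref{covector}.

Choose $c_1=c_1(k)<1/6$ so that $\{\dist(t,V)\le2c_1T\}$ fills at most a tenth of $B_T$. Let
$$\Omega=\{|t|<(k+3)T',\ \dist(t,V)>c_1T\}.$$
By Lemma \ref{returns}(iii), $w(\varphi_ty)=0$ for $t\in\Omega$ and $y\in U'$. Since $Lu=w-\int w\,d\mu$, the function $\Delta\Phi_A$ is a negligible constant on $\Omega$. After subtracting a negligible multiple of $|t|^2$ we may assume that $\Phi_A$ is harmonic there. It is bounded by $C\lambda^{s_0}$.

The set $\Omega$ is connected or has two symmetric components. Each component meets $E\cap\{\dist(t,V)\ge2c_1T\}$ in volume at least $\frac14\operatorname{vol}B_T$. Rescale by $T$, which leaves finitely many possibilities for $\Omega$ up to rotation, and apply \eqref{small} on each component.
\end{proof}

\subsection{Proof of Theorem \ref{subpoly}}
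For $y\in U'$ write $t=\sum_js_j\tau_j(y)+z$, with $z$ orthogonal to all the $\tau_j(y)$. Choose $\beta_0\in C_c^\infty(-1,1)$ with $\beta_0\ge0$ and $\sum_{l\in\Z}\beta_0(s+l)=1$. Choose a smooth $\zeta_0\ge0$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put
$$\beta(t,y)=\prod_j\beta_0(s_j),\qquad \zeta(t,y)=\zeta_0(|z|/T').$$
The product $\beta\zeta$ is supported in $|t|\le(k+2)T'$ and equals $1$ for $|t|\le R^{-C}$. By Lemma \ref{returns}(ii), the $j$-th derivatives of $\beta$ and $\zeta$ in this range are $O_j(R^{Cj})$.

Let $u_y(t)=u(\varphi_ty)$ and $Z=\zeta\nabla u_y-u_y\nabla\zeta$, with derivatives taken in $t$. Green's formula gives
\begin{equation}\label{flux}
\int\beta\zeta\,\Delta u_y\,dt=\int\beta\,u_y\,\Delta\zeta\,dt-\int\nabla\beta\cdot Z\,dt .
\end{equation}
We multiply by $\theta(y)e^{-i\lambda\xi\cdot y}$, integrate in $y$, and estimate the three terms.

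The first term on the right becomes $\int\Phi_{A_t}(t)\,dt$, where $A_t=\theta\beta\Delta\zeta$. These are amplitudes with uniform constants, and $A_t=0$ unless $t$ lies in the set of Lemma \ref{far}. So this term is negligible.

For the second term on the right, note that $\zeta$ has period $\tau_j(y)$ and that $u_y(t+\tau_j(y))=u(\varphi_t\gamma_jy)$. Hence
$$|Z(t+\tau_j(y))-Z(t)|\le R^C\lambda^{s_0-b/2}.$$
The translates of $\nabla\beta$ by the lattice $\sum\Z\tau_j(y)$ add up to zero. Folding the integral onto a fundamental domain, we find that this term is at most $R^C\lambda^{s_0-b/2}=R^C\lambda^{-n-2}$.

On the left, $\Delta u_y(t)$ equals $w(\varphi_ty)$ up to a negligible constant. For $y\in U'$,
$$e^{-i\lambda\xi\cdot y}\,w(\varphi_ty)=\sum\chi_1(t-t')\,\theta(y')\,e^{i\lambda\xi\cdot(y'-y)},$$
where the sum is over the returns $\varphi_{t'}y=y'\in U'$. By Lemma \ref{returns}(iii), on the support of $\beta\zeta$ each exponential that contributes has real part at least $\frac12$. The term $t'=0$ alone shows that the left side has real part at least $R^{-C}\delta^q\ge R^{-C}\lambda^{-n}$.

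It follows that $\lambda^2\le R^C$. This is false for large $K$, since $\lambda\ge R^K$. \qed

\section{Global rigidity}\label{rigidity}

\subsection{Setting and statement of the theorem}
Let $N$ be a simply connected nilpotent Lie group with Lie algebra $\n$, and let $\Gamma\subset N$ be a lattice. We refer to \cite{CG} for Malcev's theory of such lattices. Commuting elements $Y_1,\dots,Y_k$ of $\n$ generate a \emph{translation action} of $\R^k$ on $\Gamma\backslash N$ by right multiplication. Let $\h$ be their span. We call the action \emph{normal} if $\h$ is an ideal. We call it \emph{Diophantine} if there are $c,\kappa>0$ such that
$$\max_i|m(Y_i)|\ge c|m|^{-\kappa}$$
for every nonzero $m\in(\n/[\n,\n])^*$ which is integer valued on $\log\Gamma$. This condition involves only the associated torus $\Gamma[N,N]\backslash N$.

\begin{thm}\label{main}
For a smooth locally free action $\rho$ of $\R^k$ on a closed connected manifold, the following are equivalent.

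a) $\rho$ is GH with finite loss.

b) $\rho$ is GH with sublinear loss.

c) $\rho$ is GH and $D(T)=T^{o(1)}$.

d) $\rho$ is smoothly conjugate to a normal Diophantine translation action on a nilmanifold $\Gamma\backslash N$.

\noindent When they hold, the step of $N$ is at most $k$.
\end{thm}

Condition c) holds for every GH action whose orbit foliation is Riemannian. Because of the invariant volume it also holds in codimension one, so we recover the last case of Theorem \ref{sandfeldt}.

\begin{cor}\label{analytic}
Let $M$ and $\rho$ be real-analytic. Suppose that $\rho$ is GH and that a smooth function $u$ is analytic whenever $Lu$ is analytic. Then $\rho$ is analytically conjugate to a normal Diophantine translation action on a nilmanifold of step at most $k$.
\end{cor}

In Sections \ref{tower}--\ref{monodromy} we assume c) and construct the nilmanifold. Section \ref{converse} treats the models, and the proofs are completed in Section \ref{end}.

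\subsection{The tower of nilfactors}\label{tower}
A \emph{nilfactor} is a smooth surjection $\pi:M\to B=\Gamma\backslash N$ with connected fibers which intertwines $\rho$ with a translation action. The latter need not be locally free. Any smooth equivariant surjection is a submersion: its critical set is closed and invariant, and is not all of $M$ by Sard's theorem. So $\pi$ is a fiber bundle.

The groups $H^1(F_b,\Z)$ of the fibers form a local system on $B$. Let $W$ be its group of global sections. For each fiber $F$ it is the subgroup of monodromy invariant classes in $H^1(F,\Z)$, and $H^1(F,\Z)/W$ is torsion free.

\begin{lem}\label{extension}
Let $l$ be the rank of $W$. There is a nilfactor $\pi':M\to B'$ lifting $\pi$, where $B'\to B$ is a principal $\T^l$-bundle on which $\T^l$ acts by central translations. On each fiber $F$ of $\pi$, the map $\pi'$ induces an isomorphism of $H^1(\T^l,\Z)$ onto $W$.
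\end{lem}
\begin{proof}
Using a partition of unity on $B$, choose closed $\R^l$-valued one-forms $\eta_b$ on $F_b$ which depend smoothly on $b$ and represent a basis of $W$. The maps $f:F_b\to\T^l$ with $df=\eta_b$ form the fiber over $b$ of a principal $\T^l$-bundle $B'\to B$. Let $p(x)$ be the element of the fiber over $\pi(x)$ which vanishes at $x$. Then $p:M\to B'$ is smooth, and on each fiber it identifies $H^1(\T^l,\Z)$ with $W$.

By Nomizu's theorem \cite{N}, every real cohomology class of $B$ contains a left invariant form. So $B'$ has a connection $\vartheta$ with left invariant curvature. The horizontal lifts of $\n$ and the generators of $\T^l$ then span a central extension $\n'$ of $\n$, and they frame $B'$. Hence $B'=\Gamma'\backslash N'$ is a nilmanifold.

Put $c_i=\vartheta(dp\,X_i)$. The function $X_ic_j-X_jc_i$ is the curvature evaluated on $(Y_i,Y_j)$. It is constant and has zero average, so it vanishes. Thus the horizontal lifts $\hat Y_i$ commute, and by \eqref{cocycle} there is a smooth $g:M\to\R^l$ with $X_ig=c_i-\int c_i\,d\mu$. The map $\pi'=p\cdot\exp(-g)$ sends $X_i$ to $\hat Y_i+\int c_i\,d\mu\in\n'$.

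The set $\pi'(M)$ is minimal, so its translates by $\T^l$ are equal or disjoint. It therefore meets each fiber of $B'$ in one coset of its stabilizer. A character of $\T^l$ which is trivial on the stabilizer is constant on $\pi'(F)$. Such a character is trivial, because $H^1(\T^l,\Z)$ injects into $H^1(F,\Z)$. Hence $\pi'$ is onto. Finally, since $H^1(F,\Z)/W$ is torsion free, the fibration $F\to\T^l$ is onto on fundamental groups. So its fibers are connected.
\end{proof}

Starting from a point $B_0$ and iterating, we obtain nilfactors $\pi_s:M\to B_s$. Their dimensions are bounded, so for large $s$ we have $W=0$ and $B_{s+1}=B_s$. We must show that the fibers are then points. Let
$$V_s=\{v\in\R^k:\ d\pi_s(X_v)=0\}.$$
The condition does not depend on the point of $M$. The group $V_s$ acts on $B_{s+1}$ by central translations. It acts on each fiber $F$ of $\pi_s$ and preserves the smooth conditional probability measure $\mu_F$. The following property will be proved by induction.

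\medskip
$(P_s)$ \emph{There are $C,c>0$ such that, for all $x,y$ in one fiber of $\pi_s$ and all $T\ge1$, some $t\in V_s$ with $|t|\le T$ satisfies $d(x,\varphi_ty)\le CT^{-c}$.}

\subsection{Collapsed metrics and approximate eigenfunctions}
Fix $s$, and let $\mathcal E\subset TM$ be the bundle spanned by the $X_v$ with $v\in V_{s+1}$. For $T\ge1$ put
$$|w|_T=\dist(w,\mathcal E)+|w|/T,$$
and let $d_T$ be the associated length metric on $M$. Thus $d/T\le d_T\le2d$.

\begin{lem}\label{collapse}
(i) If $t\in V_s$ and $|t|\le T$, then $|d\varphi_tw|_T\le T^{o(1)}|w|_T$.

(ii) Fix $c>0$. If $d_T(x,y)\le\eps\le T^{-c}$, there is $t\in V_{s+1}$ with $|t|\le T^{1+o(1)}\eps$ and $d(x,\varphi_ty)\le T^{o(1)}\eps$.
\end{lem}
\begin{proof}
The seminorms $\dist(w,\mathcal E)$ and $|w|_Q+|d\pi_{s+1}w|$ both have kernel $\mathcal E$, so they are comparable. Under $d\varphi_t$ the term $|w|_Q$ grows by a factor of at most $D(T)$. The term $|d\pi_{s+1}w|$, measured in a left invariant metric, is unchanged, because $t$ acts centrally on $B_{s+1}$. Together with \eqref{first} this proves (i).

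For (ii), let $x_r$, $0\le r\le1$, be a path from $x$ to $y$ of $|\cdot|_T$-length at most $2\eps$. Define $t_r\in V_{s+1}$ by $t_0=0$ and the condition that the velocity of $r\mapsto\varphi_{t_r}x_r$ be orthogonal to $\mathcal E$. This is an ordinary differential equation. As long as $|t_r|\le T$, part (i) gives
$$|\dot t_r|\le C|d\varphi_{t_r}\dot x_r|\le T^{1+o(1)}|\dot x_r|_T .$$
So for large $T$ we have $|t_r|\le T^{1+o(1)}\eps<T$ throughout. The new path has speed $\dist(d\varphi_{t_r}\dot x_r,\mathcal E)\le T^{o(1)}|\dot x_r|_T$, and we take $t=t_1$.
\end{proof}

Suppose $V_s\neq0$. Let $\chi_T$ be a fixed smooth probability density on the unit ball of $V_s$, rescaled to radius $T$. For a function $f$ and $\alpha\in V_s^*$ put
$$f_\alpha=\int_{V_s}\chi_T(t)e^{-i\alpha(t)}f\circ\varphi_t\,dt .$$
If $|f|\le1$, integration by parts gives
\begin{equation}\label{eigen}
|X_vf_\alpha-i\alpha(v)f_\alpha|\le C|v|/T,\qquad v\in V_s .
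\end{equation}
The next statement is a quantitative form of Wiener's lemma. The norm $\|\cdot\|$ is that of $L^2(\mu_F)$.

\begin{lem}\label{wiener}
Let $d'$ be a continuous metric on a fiber $F$ of $\pi_s$. Suppose that $\varphi_t$ is $\Lambda$-Lipschitz for $t\in V_s$, $|t|\le T$, and that all pieces of $V_s$-orbits of radius $S\le T$ are $\eta$-dense. Let $f$ be $1$-Lipschitz with $|f|\le1$.

(i) The function $f_\alpha$ is $\Lambda$-Lipschitz, and $|f_\alpha|$ has oscillation at most $CS/T+\Lambda\eta$.

(ii) Let $P$ be an orthogonal projection which commutes with $V_s$. Suppose that $F$ is a union of $\mathcal N$ sets of diameter at most $\eps$, and that $\Lambda(\eps+2\eta)\le\|Pf\|$. Then $\|Pf_\alpha\|^2\ge\|Pf\|^2/4\mathcal N$ for some $\alpha$.
\end{lem}
\begin{proof}
Part (i) follows from the definition, \eqref{eigen} and the density of orbits.

For (ii), fix $x\in F$ and put $g=Pf$. Choose $t,t'$ independently with density $\chi_T$. With probability at least $1/\mathcal N$ we have $d'(\varphi_tx,\varphi_{t'}x)\le\eps$. In that case commutativity shows that $\varphi_t$ and $\varphi_{t'}$ are $\Lambda\eps$-close on the orbit piece of radius $S$ through $x$. They are then $\Lambda(\eps+2\eta)$-close on all of $F$. Hence $\|g\circ\varphi_t-g\circ\varphi_{t'}\|\le\|g\|$, which gives $|\langle g\circ\varphi_t,g\circ\varphi_{t'}\rangle|\ge\|g\|^2/2$. If $\nu$ is the spectral measure of $g$, then
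$$\int\|g_\alpha\|^2\,d\nu(\alpha)=\iint\chi_T(t)\chi_T(t')\,|\langle g\circ\varphi_t,g\circ\varphi_{t'}\rangle|^2\,dt\,dt'\ge\frac{\|g\|^4}{4\mathcal N}.$$
Since $\nu$ has mass $\|g\|^2$ and $g_\alpha=Pf_\alpha$, the claim follows.
\end{proof}

\subsection{Density of orbits in the fibers}

\begin{prop}\label{Ps}
Property $(P_s)$ holds for every $s$.
\end{prop}
\begin{proof}
Property $(P_0)$ is Lemma \ref{dense}. Assume $(P_s)$. If $V_s=0$, the fibers of $\pi_s$ are points and there is nothing to prove. By Lemma \ref{collapse}(ii) it suffices to find $c>0$ such that all fibers of $\pi_{s+1}$ have $d_T$-diameter at most $T^{-c}$ for large $T$. Suppose there is no such $c$. Then, along a sequence $T\to\infty$, there are points $x,x'$ in one fiber of $\pi_{s+1}$ with $d_T(x,x')\ge T^{-o(1)}$.

\emph{Step 1. An approximate eigenfunction.} Let $F$ be the fiber of $\pi_s$ through $x$. It fibers over the torus $\pi_{s+1}(F)$. Let $P$ be the projection of $L^2(\mu_F)$ onto the orthogonal complement of the functions on this torus. Define $f=\min(1,d_T(x,\cdot))$ on $M$, and put $\eps_0=f(x')$. Over each point of the torus within $c\eps_0$ of $\pi_{s+1}(x)$, both $\{f\le\eps_0/3\}$ and $\{f\ge2\eps_0/3\}$ have conditional measure at least $c\eps_0^n$. Hence $\|Pf\|\ge T^{-o(1)}$.

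Apply Lemma \ref{wiener} with $d'=d_T$, $\Lambda=T^{o(1)}$, $S=T^{1/2}$, $\eta=T^{-c}$ and $\eps=\|Pf\|/2\Lambda$. We may take $\mathcal N=T^{o(1)}$, since $d_T\le2d$. We obtain $g=f_\alpha$ with
\begin{equation}\label{Pg}
\|Pg\|\ge T^{-o(1)},
\end{equation}
and $|g|$ has oscillation at most $T^{-c}$ on $F$. In particular $|g|\ge T^{-o(1)}$ on $F$. The function $g$ is defined on all of $M$, where it satisfies \eqref{eigen} and is $T^{o(1)}$-Lipschitz for $d$. So $|g|\ge T^{-o(1)}$ on $\pi_s^{-1}(U)$, where $U\subset B_s$ is a ball of radius $T^{-o(1)}$ around $\pi_s(x)$. On this set put $z=g/|g|$.

\emph{Step 2. Its class is monodromy invariant.} Call a circle valued function $z'$ on a fiber of $\pi_s$ a \emph{wave} if it is $T^{o(1)}$-Lipschitz for $d$ and
$$|X_vz'-i\alpha(v)z'|\le T^{-1+o(1)}|v|,\qquad v\in V_s .$$
By $(P_s)$, used with radius $T^{1/2}$, the quotient of two waves on one fiber is within $T^{-c}$ of a constant. In particular the two waves are homotopic.

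By $(P_0)$, the translates of $U$ by the elements $t\in\R^k$ with $|t|\le T^{o(1)}$ cover $B_s$. By \eqref{first} and commutativity, $z\circ\varphi_{-t}$ is a wave on each fiber over the corresponding translate. The classes of these functions are local sections of the system $H^1(F_b,\Z)$, and they agree on overlaps. Therefore the class of $z|_F$ belongs to $W$.

\emph{Step 3. Comparison with a character.} By Lemma \ref{extension}, $z|_F$ is homotopic to the pullback $e$ of a character of the torus $\pi_{s+1}(F)$. The winding numbers of $z$ on loops of bounded length are at most $T^{o(1)}$, so $e$ is $T^{o(1)}$-Lipschitz. It satisfies $X_ve=i\alpha'(v)e$ for some $\alpha'\in V_s^*$. Write $z/e=\exp(i\psi)$. From $\int X_v\psi\,d\mu_F=0$ we get $|\alpha-\alpha'|\le T^{-1+o(1)}$, so $e$ is a wave. Thus on $F$ the function $g=|g|z$ is within $T^{-c}$ of a multiple of $e$. Since $Pe=0$, this contradicts \eqref{Pg}.
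\end{proof}

\subsection{Asymptotic cycles in the last fibers}
Now fix $s$ so large that $B_{s+1}=B_s$. Write $\pi:M\to B=\Gamma\backslash N$ for this nilfactor, and $V=V_s=V_{s+1}$. For $v\in V$ and a smooth circle valued function $z$ on a fiber $F$, the number $\int X_vz/(iz)\,d\mu_F$ depends only on the homotopy class of $z$. The same holds for continuous functions which are $C^1$ along $X_v$. The resulting functional on $H^1(F,\Z)$ is the \emph{asymptotic cycle} of $X_v$ \cite{Sc}.

\begin{prop}\label{cycle}
If $\dim F>0$, then some $X_v$ with $v\in V$ has a nonzero asymptotic cycle on $F$.
\end{prop}
\begin{proof}
Let $\delta(T)>0$ be the $d_T$-diameter of $F$. By $(P_s)$, used with radius $T^{1/2}$, we have $V\neq0$, and $\delta(T)\le T^{-2a}$ for some $a>0$ and all large $T$. Put $T'=T^{1+a}$. Since $T^a\delta(T)\to0$, there is a sequence $T\to\infty$ along which $(T')^a\delta(T')\le T^a\delta(T)$, that is,
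$$\delta(T')\le T^{-a^2}\delta(T).$$
We work along this sequence with the metric $d'=d_T/\delta(T)$, in which $F$ has diameter one. We check the hypotheses of Lemma \ref{wiener}.

By Lemma \ref{collapse}(i) we may take $\Lambda=T^{o(1)}$. By Lemma \ref{collapse}(ii) at the scale $T'$, orbit pieces of radius $S=T^{1-a/2}$ are $\eta$-dense for $d'$, with $\eta=T^{-a^2/2}$.

Fix $x\in F$. By Lemma \ref{collapse}(ii) at the scale $T$, every point of $F$ has the form $\varphi_ty$, where $t\in V$, $|t|/T\le T^{o(1)}\delta(T)$ and $d(x,y)\le T^{o(1)}\delta(T)$. For such points
$$d_T(\varphi_ty,\varphi_{t'}y')\le C|t-t'|/T+T^{o(1)}d(y,y').$$
So for $\eps\le1$ the fiber $F$ is a union of at most $(T^{o(1)}/\eps)^{n+k}$ closed sets of $d'$-diameter at most $\eps$.

For $\eps=1/(10\Lambda)$, one of these sets has measure at least $T^{-o(1)}$. Its images under $t\in V$, $|t|\le S$, have the same measure and diameter at most $1/10$, and they come within $\eta$ of every point. Hence every $d'$-ball of radius $1/4$ has measure at least $T^{-o(1)}$. Let $f$ be the $d'$-distance from an endpoint of a diameter, and let $P$ be the projection onto functions of zero average. Then $\|Pf\|\ge T^{-o(1)}$.

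Lemma \ref{wiener}, with $\eps=\|Pf\|/2\Lambda$, now gives $g=f_\alpha$ such that $\|Pg\|\ge T^{-o(1)}$ and $|g|\ge T^{-o(1)}$ on $F$. If $|\alpha|\le T^{-1+a/4}$, then by \eqref{eigen} the oscillation of $g$ would be at most $CT^{-a/4}+\Lambda\eta$, contrary to the bound on $\|Pg\|$. So $\alpha(v)>T^{-1+a/4}$ for some unit vector $v\in V$. For $z=g/|g|$ and large $T$, \eqref{eigen} gives
$$\int\frac{X_vz}{iz}\,d\mu_F=\alpha(v)+O(T^{-1+o(1)})\ne0 .\qedhere$$
\end{proof}

\subsection{Monodromy}\label{monodromy}

\begin{prop}\label{diffeo}
The translation action on $B$ is normal, and $\pi$ is a diffeomorphism.
\end{prop}
\begin{proof}
Let $Y_t\in\n$ be the image of $X_t$, and let $H=\exp\h$. The derivative of the action on $B$ induces on $\n/\h$ the map $\operatorname{Ad}(\exp(-Y_t))$. This is a quotient of the derivative on $Q$, so its norm is at most $|t|^{o(1)}$. It is also polynomial in $t$, and so it is the identity. Thus $\h$ is an ideal. By minimality, $\Gamma H$ is a dense subgroup of $N$.

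Suppose the fibers have positive dimension. We will show that $W\ne0$, contrary to $B_{s+1}=B_s$.

Let $\tilde M\to N$ be the pullback of the bundle $\pi$, with fibers $F_g$. Each inclusion $F_g\subset\tilde M$ is a homotopy equivalence. The deck group $\Gamma$ acts on $H^1(\tilde M,\Z)$, and $W$ is the subgroup of fixed classes. Take $v$ from Proposition \ref{cycle}. For a closed one-form $\omega$ on $\tilde M$ put
$$A_\omega(g)=\int_{F_g}\omega(X_v)\,d\mu_{F_g}.$$
This defines a nonzero linear map $H^1(\tilde M,\C)\to C^\infty(N)$, with $A_{\gamma^*\omega}(g)=A_\omega(\gamma g)$ for $\gamma\in\Gamma$. The lift of $\varphi_t$ to $\tilde M$ is isotopic to the identity, and preserves $X_v$ and the conditional measures. So $A_\omega$ is right $H$-invariant. As $H$ is normal, it is also left $H$-invariant.

The functions $A_\omega$ thus form a finite dimensional space which is invariant under left translation by $\Gamma H$, and hence by $N$. By Lie's theorem this space has a one dimensional subrepresentation. Its character $\chi:N\to\C^*$ is continuous and trivial on $H$, and $\chi|_\Gamma$ is a composition factor of $H^1(\tilde M,\C)$.

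We claim that $\chi=1$. For $\gamma\in\Gamma$, the number $\chi(\gamma)$ and its Galois conjugates are eigenvalues of an automorphism of $H^1(\tilde M,\Z)$. Since $\Gamma$ is finitely generated, $\chi(\Gamma)$ lies in the unit group of a number field. Let $\iota$ run through the complex embeddings of this field. The homomorphism $\ell(\gamma)=(\log|\iota\chi(\gamma)|)_\iota$ has discrete image, and by Malcev's theorem it extends to a continuous homomorphism on $N$.

Write $\exp Y_t=\gamma_tg_t$, with $\gamma_t\in\Gamma$ and $g_t$ in a fixed compact set. The lift of $\varphi_t$ followed by $\gamma_t^{-1}$ maps the fiber over the identity onto $F_{g_t}$. By \eqref{first}, this map and its inverse are $C(1+|t|)^2$-Lipschitz. So $\gamma_t^{\pm1}$ act on $H^1(\tilde M,\C)$ with norm at most $C(1+|t|)^2$, and $\ell(\exp Y_t)=O(\log(2+|t|))$. This expression is linear in $t$, so $\ell(H)=0$.

By density, $\ell(N)=\ell(\Gamma)$. This set is connected and discrete, so $\ell=0$. By Kronecker's theorem $\chi(\Gamma)$ is finite. Density and connectedness now give $\chi=1$.

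It remains to recall that a finite dimensional complex representation of a nilpotent group with a trivial composition factor has a nonzero fixed vector. Indeed, if the representation is not trivial, choose $z\ne1$ in the center of the image. The trivial factor occurs in the generalized $1$-eigenspace of $z$. The quotients $\ker(z-1)^{j+1}/\ker(z-1)^j$ embed in $\ker(z-1)$, so the factor occurs in this proper subrepresentation. Induction on the dimension gives the fixed vector. The fixed space of $\Gamma$ is defined over $\mathbb Q$, so $W\ne0$.

The fibers are therefore connected and of dimension zero, and $\pi$ is a diffeomorphism.
\end{proof}

\subsection{Tame inverse of the Laplacian for normal actions}\label{converse}

\begin{prop}\label{models}
A normal Diophantine translation action of $\R^k$ on $\Gamma\backslash N$ is GH with finite loss, and the step of $N$ is at most $k$.
\end{prop}
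\begin{proof}
Here we write $X_i=Y_i$. Let $\n_1=\n$, $\n_{j+1}=[\n_j,\n]$ and $\h_1=\h$, $\h_{j+1}=[\h_j,\n]$. Then $\h_j\subset\h\cap\n_j$. The functions of zero average in $L^2(\Gamma\backslash N)$ form an orthogonal sum of $N$-invariant spaces $\mathcal H_{j,m}$. Here $m$ is a nonzero integral functional on $\n_j/\n_{j+1}$, and each $Z\in\n_j$ acts on $\mathcal H_{j,m}$ as $2\pi i\,m(Z)$.

Fix a rational basis of $\n$. Given $m$, there are basis elements $Z_2,\dots,Z_j$ for which
$$m'(Y)=m([\dots[[Y,Z_2],Z_3],\dots,Z_j])$$
is a nonzero functional on $\n/\n_2$. It is rational with bounded denominator, and $|m'|\le C|m|$. The Diophantine condition applied to $m'$ gives $Z\in\h_j$ with $|Z|\le C$ and $|m(Z)|\ge c|m|^{-\kappa}$. In particular $\h_j\ne0$ whenever $\n_j\ne0$. The spaces $\h_j$ decrease strictly until they vanish, so the step is at most $k$.

It also follows that the joint spectrum of $(-iX_1,\dots,-iX_k)$ on $\mathcal H_{j,m}$ lies in $\{|\alpha|\ge c|m|^{-\kappa}\}$. Let $p(X)$ denote the spectral multiplier with symbol $p(\alpha)$, and fix an integer $\sigma\ge2\kappa$. For $f$ of zero average we obtain
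\begin{equation}\label{mult}
\|p(X)f\|_0\le C\|f\|_\sigma\quad\text{whenever }|p(\alpha)|\le|\alpha|^{-2}.
\end{equation}

Take $p_\eps(\alpha)=(\eps+|\alpha|^2)^{-1}$. Then $p_\eps(X)$ is convolution along the orbits with an exponentially decaying kernel. Since $\h$ is an abelian ideal, for $Y\in\n$ we have
$$Y(f\circ\varphi_t)=(Yf+[Y,X_t]f)\circ\varphi_t,\qquad [Y,X_t]\in\h .$$
So $p_\eps(X)$ preserves smoothness, and
$$Yp(X)=p(X)Y+(Y^\sharp p)(X),$$
where $Y^\sharp$ is a linear vector field in the variable $\alpha$. This identity holds for $p_\eps$ and for its iterated derivatives along linear vector fields. Those derivatives are $O(|\alpha|^{-2})$ uniformly in $\eps$. By \eqref{mult}, therefore, $\|p_\eps(X)f\|_r\le C_r\|f\|_{r+\sigma}$ for all $r$.

Letting $\eps\to0$, we solve $Lu=f$ with loss $\sigma$ for every smooth $f$ of zero average. A distributional solution differs from this one by a distribution which annihilates all functions of zero average, that is, by a constant. So the action is GH.
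\end{proof}

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{analytic}}\label{end}

\begin{proof}[Proof of Theorem \ref{main}]
Clearly a) implies b), and b) implies c) by Theorem \ref{subpoly}. Under c), Proposition \ref{diffeo} conjugates $\rho$ to a normal translation action. Applying \eqref{loss} with $r=0$ to the characters of the associated torus shows that this action is Diophantine. Proposition \ref{models} shows that d) implies a), and bounds the step.
\end{proof}

\begin{proof}[Proof of Corollary \ref{analytic}]
By \cite{Mo}, $M$ has an analytic Riemannian metric. Let $\Lambda=(1-\Delta_M)^{1/2}$. The analytic functions form the union of the domains of $e^{c\Lambda}$, $c>0$ \cite{Se}. By hypothesis, the domain of $e^\Lambda$ is covered by its closed subsets $\{f:\|e^{\Lambda/j}Gf\|_0\le j\}$. Baire's theorem gives $c>0$ with
$$\|e^{c\Lambda}Gf\|_0\le C\|e^\Lambda f\|_0 .$$
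Let $\Pi_j$ be the spectral projection onto $2^j\le\Lambda<2^{j+1}$. Then, in operator norm on $L^2$,
$$\|\Pi_lG\Pi_j\|\le C\min\big\{2^{j\sigma(0)},\ \exp(2^{j+1}-c2^l)\big\}.$$
Use the first bound when $c2^l\le2^{j+2}$ and the second otherwise. For $r\ge1$ this gives $\|G\Pi_jf\|_r\le C_r2^{j(r+\sigma(0))}\|\Pi_jf\|_0$. So the loss is at most $\sigma(0)+1$, and Theorem \ref{main} applies.

We show by induction that each $\pi_s$ is analytic. If $\pi_s$ is analytic, then $\pi_{s+1}$ is a smooth section of the analytic torus bundle $\pi_s^*B_{s+1}$ over $M$. By \cite{Mo} and polynomial approximation, there is an analytic map from $M$ to the total space which is $C^1$-close to this section. Composing it with the inverse of its projection to $M$, we get a nearby analytic section $p$. Write $\pi_{s+1}=p\cdot\exp g$, with $g$ smooth and vector valued. By equivariance each $X_ig$ is analytic. Hence so are $Lg$, $g$ and $\pi_{s+1}$.
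\end{proof}

\section{Further remarks}\label{remarks}

\subsection{Examples of every step}
Let $N_0$ be the group of unipotent upper triangular matrices of size $r+1$. For $1\le j\le r$, the matrices supported in the first $j$ rows and the last $r+1-j$ columns form an abelian ideal $\mathfrak a_j$ of its Lie algebra. Let $\mathbb K$ be a totally real field of degree $r$, with embeddings $\iota_1,\dots,\iota_r$. Then $\Gamma=N_0(\mathcal O_{\mathbb K})$ is a lattice in $N=N_0^r$, and $\h=\mathfrak a_1\times\dots\times\mathfrak a_r$ is an abelian ideal.

The characters of the associated torus are given by vectors $(m_1,\dots,m_r)$ with entries in a fixed fractional ideal. The restriction of such a vector to $\h$ has the components $\iota_j(m_j)$. Norms of nonzero elements of the fractional ideal are bounded away from zero, so the action is Diophantine. Thus every step $r$ occurs in Theorem \ref{main}. Other GH actions of higher step are announced in \cite{S}.

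\subsection{Actions with at least linear loss}
By Theorem \ref{main}, a GH action either has finite loss, or satisfies $\sigma(r)\ge cr$ for all large $r$. Both cases occur among the GH actions of $\R^2$ studied in \cite{D}. There $\n$ has step two, $X_1$ is Diophantine modulo $[\n,\n]$, and $X_2$ is a Diophantine vector in $[\n,\n]$. Such an action is normal exactly when $[X_1,\n]\subset\R X_2$. This always holds on Heisenberg nilmanifolds, and never holds for the free 2-step algebra on three generators.

Consequently, the tame estimate for $L^{-1}$ mentioned in the remark at the end of \cite[Section 4.4]{D} requires normality. The rigidity theorem of that paper does not depend on the remark. Our proof does not address Question \ref{question} for actions whose loss is at least linear.

\subsection{Tame coboundary operators do not suffice}
It is natural to try to include all the examples of \cite{D} by asking only for tame inverses of the coboundary operators. Weyl chamber flows show that triviality of the first cohomology is not enough \cite{DTW}. The following example shows that tame triviality in all degrees is not enough either.

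\begin{prop}
There is a locally free volume preserving action of $\R^2$ on a closed five dimensional manifold whose fundamental group has exponential growth, together with tame operators $K_1,K_2$ which commute with the action and satisfy $X_1K_1f+X_2K_2f=f-\int f\,d\mu$.
\end{prop}
\begin{proof}
Let $\mathbb K$ be a totally real cubic field. The logarithms of its totally positive units form a lattice in $\mathfrak a=\{b\in\R^3:\ b_1+b_2+b_3=0\}$. Let $M$ be the quotient of $\R^3\times\mathfrak a$ by the maps $(y,b)\mapsto(uy+l,\ b+\log u)$, where $u$ is such a unit and $l\in\mathcal O_{\mathbb K}$. It is a $\T^3$-bundle over $\T^2$ with hyperbolic monodromy. The fields $Z_j=e^{b_j}\partial_{y_j}$ descend to $M$. Take the commuting pair
$$X_1=\partial_{b_2}-\partial_{b_3},\qquad X_2=Z_1 .$$

The operator $\Box=Z_1Z_2Z_3=\partial_{y_1}\partial_{y_2}\partial_{y_3}$ commutes with the $Z_j$ and with differentiation in $b$. Its eigenvalues on the nontrivial characters of a fiber are $(2\pi i)^3$ times norms of nonzero elements of a fractional ideal. So on functions of zero fiberwise average, $\Box^{-1}$ is bounded in every Sobolev norm. On these functions put $K_1=0$ and $K_2=Z_2Z_3\Box^{-1}$.

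On the base, $X_1$ is a linear vector field whose slope is a ratio of logarithms of multiplicatively independent algebraic numbers. It is Diophantine by \cite[Theorem 3.1]{Ba}. On functions of zero average on the base put $K_1=X_1^{-1}$ and $K_2=0$. Finally, let both operators vanish on constants.
\end{proof}

\begin{thebibliography}{FFRH}

\bibitem[Ba]{Ba} A. Baker, \emph{Transcendental number theory}, Cambridge University Press, 1975.

\bibitem[BG]{BG} Yu. Brudnyi and M. Ganzburg, \emph{On an extremal problem for polynomials in $n$ variables}, Math. USSR Izv. 7 (1973).

\bibitem[Ca]{Ca} Y. Carri\`ere, \emph{Feuilletages riemanniens \`a croissance polyn\^omiale}, Comment. Math. Helv. 63 (1988).

\bibitem[CG]{CG} L. Corwin and F. Greenleaf, \emph{Representations of nilpotent Lie groups and their applications, Part I}, Cambridge University Press, 1990.

\bibitem[CR]{CR} J. Cygan and L. Richardson, \emph{$D$-harmonic distributions and global hypoellipticity on nilmanifolds}, Pacific J. Math. 147 (1991).

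\bibitem[D]{D} D. Damjanovi\'c, \emph{Actions with globally hypoelliptic leafwise Laplacian and rigidity}, arXiv:1307.3661 (numbering follows this version); J. Anal. Math. 129 (2016), 139--163.

\bibitem[DTW]{DTW} D. Damjanovi\'c, J. Tanis and Z. Wang, \emph{On globally hypoelliptic abelian actions and their existence on homogeneous spaces}, Discrete Contin. Dyn. Syst. 40 (2020); arXiv:2007.00438.

\bibitem[FFRH]{FFRH} L. Flaminio, G. Forni and F. Rodriguez Hertz, \emph{Invariant distributions for homogeneous flows and affine transformations}, J. Mod. Dyn. 10 (2016).

\bibitem[F]{F} G. Forni, \emph{On the Greenfield--Wallach and Katok conjectures in dimension three}, Contemp. Math. 469 (2008).

\bibitem[GW]{GW} S. Greenfield and N. Wallach, \emph{Globally hypoelliptic vector fields}, Topology 12 (1973).

\bibitem[Gr]{Gr} M. Gromov, \emph{Almost flat manifolds}, J. Differential Geom. 13 (1978).

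\bibitem[Ko]{Ko} A. Kocsard, \emph{Cohomologically rigid vector fields: the Katok conjecture in dimension 3}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009).

\bibitem[LM]{LM} A. Logunov and E. Malinnikova, \emph{Quantitative propagation of smallness for solutions of elliptic equations}, Proc. ICM 2018; arXiv:1711.10076.

\bibitem[Mo]{Mo} C. Morrey, \emph{The analytic embedding of abstract real-analytic manifolds}, Ann. of Math. 68 (1958).

\bibitem[N]{N} K. Nomizu, \emph{On the cohomology of compact homogeneous spaces of nilpotent Lie groups}, Ann. of Math. 59 (1954).

\bibitem[RH]{RH} F. Rodriguez Hertz and J. Rodriguez Hertz, \emph{Cohomology free systems and the first Betti number}, Discrete Contin. Dyn. Syst. 15 (2006).

\bibitem[S]{S} S. Sandfeldt, \emph{Classification of abelian actions with globally hypoelliptic orbitwise laplacian I: The Greenfield--Wallach conjecture on nilmanifolds}, arXiv:2409.15646.

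\bibitem[Sc]{Sc} S. Schwartzman, \emph{Asymptotic cycles}, Ann. of Math. 66 (1957).

\bibitem[Se]{Se} R. Seeley, \emph{Eigenfunction expansions of analytic functions}, Proc. Amer. Math. Soc. 21 (1969).

\end{thebibliography}

\end{document}
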